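# An algorithm that classifies the tight contact structures on atoroidal 3-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give an algorithm that lists the tight contact structures on any closed irreducible atoroidal 3-manifold, one from each isotopy class. It also decides whether a given contact structure on such a manifold is tight, and whether two tight ones are isotopic. In particular, these problems are solvable for all closed hyperbolic 3-manifolds.

## 1. Introduction

Wu [Wu] showed that certain Legendrian surgeries give non-isotopic contact structures, as a step towards classifying the tight structures on $-\Sigma(2,3,6n-1)$. The underlying problem is to list the tight contact structures on a closed 3-manifold and to recognise which one a given construction produces.

Throughout, $M$ is closed, connected, oriented, irreducible and *atoroidal*: it contains no embedded incompressible torus. Contact structures are positive and cooriented. Every contact structure can be specified by finite data, namely a triangulation with a system of arcs in each face (§4). Surgery diagrams and open books can be converted to this form (§9).

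**Theorem A.** *There is an algorithm which, given a triangulation of any such $M$,*

1. *outputs one representative of each isotopy class of tight contact structures on $M$;*
2. *decides whether a given contact structure on $M$ is tight;*
3. *decides whether two given tight contact structures on $M$ are isotopic.*

Thus one can decide whether a closed hyperbolic 3-manifold carries a tight contact structure, and compute how many it carries. Legendrian surgery preserves tightness [Wa], so one can also decide whether two Legendrian surgeries on closed tight manifolds give isotopic structures on $M$. No hypothesis on fillability or contact invariants is needed.

**Previous results.**

- Colin, Giroux and Honda [CGH] proved that $M$ carries finitely many tight structures up to isotopy. Their proof does not determine which candidates are tight or which are isotopic, and they ask for effective estimates.
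- Honda [H2] gave an algorithm for handlebodies with fixed boundary data. Dynnikov and Prasolov [DP] gave one for comparing Legendrian links in $S^3$.
- Explicit lists are known for special families. Wu's Brieskorn spheres were settled by Ghiggini and Van Horn-Morris [GV]. Cavallo and Matkovič [CM] classified the negative-twisting structures on Seifert spaces over $S^2$. Hyperbolic examples include some surgeries on the figure-eight knot [CoM].

To my knowledge, none of the three parts of Theorem A was known for the class of closed hyperbolic manifolds. The algorithm is not practical, and toroidal manifolds are not treated.

**Method.** Make the 1-skeleton Legendrian. Its exterior is a handlebody, so Honda's algorithm applies for each fixed amount of twisting along the edges. The difficulty is that an isotopy, or an overtwisted disc, may appear only after an unknown number of stabilizations. We bound that number.

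A highly twisted skeleton either destabilizes robustly (§4) or is approximated by a measured lamination of Euler characteristic zero (§5). In the second case, a few extra stabilizations let us remove a definite fraction of the twisting by a light bulb trick (§§6–7). A peak-reduction argument shows that all these reductions are consistent (§8).

Lemma 5.1 is a variant of the normal form of [CGH], and Lemma 6.1 follows work of Li [L1, §4].

## 2. Legendrian graphs

We use convex surface theory [Gi, H1], the uniqueness of the tight ball [El], and the following standard facts.

**(F1)** Let $c$ be a bypass attaching arc on the convex boundary of a tight ball. Exactly one of the two bypass moves along $c$, from inside or from outside, leaves the dividing set connected. Call $c$ *inner* or *outer* accordingly. The ball contains a bypass along $c$ exactly when $c$ is inner. Attaching a bypass from outside along an outer arc gives a tight ball. Two bypasses on opposite sides of the same arc have an overtwisted neighbourhood. See [H2].

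**(F2)** The Legendrian realization of an arc on a convex surface depends only on its isotopy class, with fixed ends, transverse to the dividing set. Each crossing contributes $-\frac12$ to its twisting. Removing a bigon is a destabilization [EH].

**(F3)** A smooth isotopy between Legendrian graphs, fixed near vertices and endpoints, can be replaced by a Legendrian isotopy after stabilizing the edges. One cuts the isotopy into moves supported in Darboux balls and applies [FT].

**(F4)** Two unknotted Legendrian arcs in a tight ball which agree near their ends are stabilizations of a common arc [EF].

Let $G\subset M$ be a graph. Fix a standard contact ball around each vertex, in which the edges are Legendrian, and fix a framing of each edge. A *realization* $L$ of $G$ is a contact structure on $M$ which is the fixed one near the vertices and makes $G$ Legendrian, up to homotopy through such structures.

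Let $n_e$ be minus the twisting along the edge $e$. We normalize it by an additive constant so that $e$ has a standard *tube*
$$D^2\times[0,2n_e+2],\qquad \ker(\cos\pi z\,dx-\sin\pi z\,dy).$$
The Legendrian segments $\{\mathrm{pt}\}\times[0,2n_e+2]$ are *rulings*. The $n_e+1$ pieces of height 2 are *periods*. If $\phi$ is the polar angle, the dividing set on the side of the tube is
$$z+\phi/\pi\in\tfrac12+\mathbb Z.$$

We consider only realizations with all $n_e\ge0$. If a construction gives twisting that is merely bounded below, we add a fixed number of stabilizations. Write $n(L)=(n_e)$, and call $|L|=\sum n_e$ the *weight*. Inequalities between vectors are coordinatewise.

Let $X$ be the exterior of the vertex balls and tubes. Realizations with twisting $n$ correspond to isotopy classes of contact structures on $X$ with a fixed dividing set $\Gamma_n$. A realization is *loose* if $X$ is overtwisted.

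Define a graph $\mathcal R=\mathcal R(G)$ as follows. Its vertices are the realizations, with all loose ones identified to a single vertex $*$. Each realization is joined to its positive and negative stabilizations along each edge of $G$. The subgraph $\mathcal R_N$ consists of $*$, the vertices of weight at most $N$, and the stabilizations starting at weight less than $N$. Bounds on the twisting along a path refer to its non-loose vertices.

**Lemma 2.1.** *The components of $\mathcal R$ not containing $*$ correspond bijectively to the isotopy classes of tight contact structures on $M$. All overtwisted realizations lie in the component of $*$.*

*Proof.* Every contact structure is isotopic to a realization. A path of contact structures between two realizations can be made constant near the vertices, because the space of germs at a point is homotopy equivalent to $S^2$. By Gray stability and (F3), two realizations are therefore isotopic as contact structures exactly when they have a common stabilization. An overtwisted structure has a loose realization, since $G$ can be moved off an overtwisted disc. ∎

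Theorem A will follow from the next statement.

**Theorem B.** *Let $G$ be the 1-skeleton of a simplicial triangulation of $M$. For every $N_0$ above a computable bound:*

1. *every component of $\mathcal R$ meets $\mathcal R_{N_0}$;*
2. *two vertices of $\mathcal R_{N_0}$ that are joined in $\mathcal R$ are joined in $\mathcal R_{2N_0}$.*

**Constants.** The letter $C$ denotes constants computable from the finite topological data fixed so far. They never depend on a realization, and the same holds for $O(1)$. We write $L\approx L'$ if the distance between them in $\mathcal R$ is at most $C$. They are then joined by a path with $n\le\max(n(L),n(L'))+C$.

We repeatedly use the following consequence of (F3). Suppose two Legendrian graphs differ only inside a standard ball, in one of finitely many given ways, and are smoothly isotopic there rel boundary. Then they are $\approx$-related. The constant is found by searching through moves on front diagrams.

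## 3. Operations on realizations

A *pattern* on a graph $Z$ is a graph $P$ in the neighbourhood of $Z$ whose vertices lie in the vertex balls and which meets the tubes in rulings. For a vector $w$ indexed by the edges of $Z$, put
$$\ell_P(w)_p=\sum_z m_{pz}w_z,$$
where $m_{pz}$ counts the passages of the edge $p$ through the tube of $z$.

Fix Legendrian representatives of $P$ in the vertex balls. Every realization $\zeta$ of $Z$ then gives a realization $P\zeta$ of $P$. If $P$ comes with an isotopy to $G$, we regard $P\zeta$ as a realization of $G$.

**Lemma 3.1.** *We have $n(P\zeta)=\ell_P(n(\zeta))+O(1)$. The map $\zeta\mapsto P\zeta$ preserves looseness and is $C$-Lipschitz. Up to $\approx$, it is independent of the choices and is compatible with taking subgraphs and composing patterns.*

*Proof.* A ruling has the same twisting as the core of its tube, and the exterior of $P$ contains that of $Z$. A stabilization of $\zeta$ can be made inside one period, so it changes $P\zeta$ by one of finitely many modifications in a standard ball. The choices, and the discrepancies in the last assertion, are confined to the vertex balls. ∎

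A *disc move* replaces an arc of a graph $P$ by another arc, giving $P'$, where the two arcs bound a disc whose interior misses $P\cup P'$.

**Lemma 3.2.** *Suppose $P$ and $P'$ differ by a disc move and $P\cup P'$ is a pattern on $Z$. Then $P\zeta$ and $P'\zeta$ are joined by a path with $n\le\max(n(P\zeta),n(P'\zeta))+C$.*

*Proof.* Realize $P\cup P'$ using $\zeta$. If this realization is loose, both vertices are $\approx *$.

Otherwise the move gives a convex disc $D$ in its exterior, with no closed dividing curves. After a fixed change of framings, $\partial D$ consists of a ruling along each of the two arcs, together with two fixed arcs on vertex balls. Join a point of each fixed arc to its vertex by a fixed Legendrian arc.

Every arc of $D$ between these two points now gives a realization. The two arcs parallel to $\partial D$ give $P\zeta$ and $P'\zeta$, up to $\approx$. By (F2), both are stabilizations of the realization given by an arc without bigons. ∎

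The next lemma is a Legendrian light bulb trick; compare the treatment of cut edges in [LO].

**Lemma 3.3.** *Suppose a sphere meets a graph $Y$ transversely in a single point, on an edge $z$. There is a 1-Lipschitz map $\zeta\mapsto\zeta^\flat$ of $\mathcal R(Y)$, fixing $*$, such that $n_z(\zeta^\flat)=0$ and $\zeta$ is obtained from $\zeta^\flat$ by stabilizing $z$.*

*Proof.* The sphere meets the exterior in a disc $E$ whose boundary crosses the dividing set twice. Let $\psi$ be the twist of the exterior along $E$, in the direction that increases $n_z$ by one. It preserves looseness and commutes with stabilization of the other edges.

Let $\zeta$ be non-loose. Then $E$ can be made convex with one dividing arc, so the sphere has a tight neighbourhood. Stabilize $z$ inside this neighbourhood. In the exterior, this replaces the tight ball $E\times I$ by a tight ball whose dividing curve is twisted once along $\partial E\times I$.

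By uniqueness of the tight ball, the result is $\psi_*\zeta$, for either sign of stabilization. Put $\zeta^\flat=\psi_*^{-n_z}\zeta$. ∎

Let $Z\supset G$. A *scheme* on $Z$ consists of:

- patterns $P_0=G,P_1,\dots,P_r$ on $Z$, with consecutive ones related as in Lemma 3.2;
- a pattern $Y$ on $Z$, with an edge $z$ and a sphere as in Lemma 3.3;
- a pattern $Q$ on $Y$ whose composite with $Y$ is $P_r$.

The scheme defines a map $\Phi\zeta=Q((Y\zeta)^\flat)$ from $\mathcal R(Z)$ to $\mathcal R(G)$. Let $\ell_\Phi$ be $\ell_{P_r}$ with the contribution of $z$ omitted. Its coefficients are nonnegative. The three lemmas give the following.

**Proposition 3.4.** *The map $\Phi$ fixes $*$, is $C$-Lipschitz, and satisfies $n(\Phi\zeta)\le\ell_\Phi(n(\zeta))+C$. For every $\zeta$, the vertices $P_0\zeta$ and $\Phi\zeta$ are joined by a path with*
$$n\le\max_i\ell_{P_i}(n(\zeta))+C.$$

## 4. Positions and visible bypasses

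In §§4–7, $G$ is the 1-skeleton of a regular cell decomposition of $M$, meaning that all closed cells are embedded. Frame the edges so that the faces meet the tubes along rulings. The faces cut $X$ into balls $B_t$, one for each 3-cell $t$.

A *position* $\sigma$ is a realization $L(\sigma)$ together with convex representatives of the faces, with Legendrian boundary, such that every $B_t$ is tight. We write $|\sigma|$ and $n(\sigma)$ for its weight and twisting. Every non-loose realization has a position.

A position is determined by the dividing arcs in the faces. The only condition on these arcs is that the dividing set $\gamma_t$ on each $\partial B_t$ is connected after rounding corners.

A *move* pushes a face across a bypass lying in an adjacent ball. It is *fatal* if the attaching arc is inner for the ball on the other side. In that case $L(\sigma)$ is loose, by (F1). Otherwise the result is another position.

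**Theorem 4.1 (Honda [H2]).** *Any two positions of a non-loose realization are related by moves. Any position of a loose realization is related by moves to one that admits a fatal move.*

Honda states this for discs cutting a handlebody into one ball. His proof, by isotopy discretization, is the same for several balls.

For each edge $e$ of $t$, fix a ruling $e_t\subset\partial B_t$. It meets $\gamma_t$ in consecutive points $p_1,\dots,p_{2n_e+2}$. When $n_e\ge10$, a bypass $m\subset B_t$ attached along some $[p_i,p_{i+2}]$ is called *visible*. Adding $m$ to the tube destabilizes $e$ [EH]. We write $mL$ for the resulting realization.

**Lemma 4.2.**

1. *If $L$ is a single stabilization of a non-loose $L'$, then $L'=mL$ for a visible bypass in some position of $L$, provided the stabilized edge has $n_e(L)\ge10$.*
2. *Let $m,m'$ be visible in a position of $L$. If they are disjoint, or belong to the same pair $(e,t)$, then $mL$ and $m'L$ are joined in $\mathcal R_{|L|-1}$.*

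*Proof.* The union $W$ of $B_t$ with the tube of $e$ is a tight ball. Indeed, the tube model is invariant under horizontal translations, so $W$ is $B_t$ with an invariant collar attached along a strip.

(1) Take a position of $L'$ and stabilize inside a tube. The layer between the two tubes is a collar with one bypass, attached along a ruling. Extend the faces across this layer, avoiding the bypass, and make them convex. Each altered ball lies in one of the balls $W$, so it is tight.

(2) If both bypasses belong to $(e,t)$, the two destabilized edges are unknotted in $W$. By (F4), they are related by alternately removing and adding one stabilization. Disjoint bypasses on different edges give a common destabilization.

There remain bypasses on one edge in different balls. Number the dividing strands consecutively by the value of $z+\phi/\pi$, for $0\le\phi<2\pi$. Let the first attaching arc lie at $\phi=0$ and cross strands $0,1,2$. Let the second cross strands $j,j+1,j+2$. Performing both bypass moves has one of three outcomes:

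- If $j=1$, there is a contractible dividing curve, so $mL=m'L=*$.
- If $j=0$ or $2$, the twisting drops by one. Each bypass is trivial after the other is attached, so $mL=m'L$.
- Otherwise the twisting drops by two, giving a common destabilization. ∎

The construction in (1) works equally well when $n_e(L)<10$. We call the resulting bypass, or any bypass in $B_t$ along $[p_i,p_{i+2}]$ with $1\le n_e<10$, a *short* bypass. It also defines a destabilization $mL$.

View $\partial B_t$ from outside. A *turn* of $e_t$ is a component of $\gamma_t\setminus e_t$ that leaves some $p_i$ to the left and reaches $p_{i+2}$ from the right. This is the picture for a ruling on the boundary of a tube with capped ends, where all the arcs $[p_i,p_{i+2}]$ are outer.

**Lemma 4.3.** *If every $[p_i,p_{i+2}]$ is outer, then all but two components of $\gamma_t\setminus e_t$ are turns.*

*Proof.* The points $p_i,p_{i+1}$ divide $\gamma_t$ into a left arc and a right arc. The arc $[p_i,p_{i+2}]$ is outer exactly when $p_{i+2}$ lies on the left one.

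We claim that $p_1,\dots,p_{i+1}$ cut $\gamma_t$ into turns, an arc joining the right sides of $p_1,p_2$, and an arc joining the left sides of $p_i,p_{i+1}$. This is clear for $i=1$. The next point $p_{i+2}$ lies on the last arc, and cuts it into a turn and an arc joining the left sides of $p_{i+1},p_{i+2}$. The claim follows by induction. ∎

Call a position *rich* if, for some $(e,t)$, more than 30 components of $\gamma_t\setminus e_t$ are not turns. Otherwise call it *poor*.

**Lemma 4.4.** *Let $\sigma$ be a rich position of $L$.*

1. *There are visible bypasses. The realizations $mL$, for all visible or short $m$, lie in one component of $\mathcal R_{|L|-1}$.*
2. *For each non-fatal move, some bypass is visible both before and after it.*
3. *If there is a fatal move, then $mL$ is loose for some visible $m$.*

*Proof.* Let $(e,t)$ witness richness, so that $n_e\ge10$. Lemma 4.3 and (F1) give a visible bypass for $(e,t)$.

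Now remove from $B_t$ any one bypass whose attaching arc misses $e_t$. This changes at most three components of $\gamma_t\setminus e_t$. By Lemma 4.3 the smaller ball still contains a visible bypass for $(e,t)$, and this is disjoint from the one removed.

For (1), any visible or short bypass not belonging to $(e,t)$ is thus disjoint from one that does. Apply Lemma 4.2(2). A short bypass lies on an edge other than $e$, so it gives a common destabilization directly.

For (2), choose $m$ disjoint from the bypass of the move.

For (3), there are two bypasses along the same arc, lying in different balls. Choose $m$ disjoint from both. Their overtwisted neighbourhood lies in the exterior of $mL$. ∎

## 5. Poor positions are layered

Subdivide the edges at finitely many points. A *normal disc* is a disc in a 3-cell whose boundary meets the 1-skeleton, and meets each original edge at most once. Its *type* records the faces and sub-edges that its boundary crosses. The type of an arc in a face is the pair of sub-edges it joins.

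A set of disjointly realizable disc types defines a branched surface [FO]. Each nonnegative real solution $x$ of the matching equations gives a measured lamination $\lambda_x$ transverse to $G$. Let $n(x)_e$ be the measure of $e$.

Call the branched surface *flat* if every closed surface it carries has Euler characteristic zero. Flatness is decidable, because Euler characteristic is linear in $x$.

**Lemma 5.1.** *There is a computable finite list of flat branched surfaces with the following property. For each poor position $\sigma$, one of them has a solution $x$ such that the number of dividing arcs of each type is twice its $x$-measure, up to $O(1)$. There are at most $C$ other dividing arcs. In particular, $n(\sigma)=n(x)+O(1)$.*

*Proof.* **Almost all turns are normal.** Suppose a turn $c$ of $e_t$ meets another ruling $e'_t$ at least twice. Closing $c$ up along $e_t$ gives a simple closed curve on a sphere, so $e'_t$ crosses $c$ in both directions. Hence $c$ contains a component of $\gamma_t\setminus e'_t$ with both ends on the same side of $e'_t$. Such a component is not a turn.

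Since $\sigma$ is poor, all but $C$ turns therefore meet each other chosen ruling at most once and miss the vertex balls. Call these turns *regular*.

**The solution $x$.** All but $C$ face arcs lie on regular turns in both adjacent balls, and these arcs join different edges. Subdivide the edges at the ends of the remaining arcs. The arcs of any one type are then consecutive. So the heights of their two ends are related by one isometry $z\mapsto\pm z+c$.

Discard the boundedly many turns that pass near a subdivision point. Each remaining regular turn has a disc type. The turns of a given type start at consecutive points. After we discard boundedly many at either end, they fill an annulus, and annuli of different types are disjoint. Thus the surviving types are disjointly realizable.

The numbers of turns of each type, counted from one of its edges, satisfy the matching equations up to $O(1)$. By the error bound for linear systems [Ho], they are within $O(1)$ of a nonnegative solution $2x$ using only those types.

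**Flatness.** Follow a regular turn leftwards, orienting the edges it meets so that it crosses all of them from right to left. Let $a_i$ be the angle that $B_t$ occupies at the $i$-th edge.

Crossing the side of that tube changes the height by $-a_i/\pi$, and each of the two rounded corners adds $\frac12$. Crossing the $i$-th face adds a constant $c_i$, which depends only on the directed, cooriented arc type. A turn rises by 2, so
$$\sum_i c_i+\sum_i(1-a_i/\pi)=2.$$

Take a closed cooriented surface built from these disc types, with $V$ vertices, $E$ edges and $F$ discs. Sum the identity over its discs. Each edge is traversed once in each direction, so the $c_i$ cancel. There are $2E$ corners, and the angles at each vertex sum to $2\pi$. Hence $2E-2V=2F$, so the Euler characteristic is zero. For a one-sided surface, apply this to the boundary of its neighbourhood.

As our list, take all flat branched surfaces with at most $C$ subdivision points. ∎

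### The chord graph

Fix $q\ge1$ and mark interior points $v_0,\dots,v_q$ on every edge. For each face and each pair of marked points on different edges of it, take a parallel copy of the face and draw a *chord* in that copy joining the pair. Stack the copies in lexicographic order, regarding $v_j$ as $j/q$.

Let $Z_q$ be the union of $G$ and the chords. It is again the 1-skeleton of a regular cell decomposition. Moreover $Z_q\subset Z_{q'}$ when $q$ divides $q'$.

A position $\sigma$ gives a realization $Z_q(\sigma)$ as follows. Put $v_j$ in period number $\lfloor jn_e/q\rfloor$, at a relative height that depends only on $j$ and increases with $j$. Take the copies of each face in a thin invariant neighbourhood. Join $v_j$ to the relevant copies by fixed Legendrian arcs in its period. Finally, Legendrian realize each chord without bigons.

For a solution $x$, place $v_j$ at the fraction $j/q$ of the measure of its edge. Define a vector $w(x)$ on the edges of $Z_q$. A piece of $G$ receives its measure, and a chord receives the measure of the leaves in its face that separate its ends. The function $w$ is continuous, homogeneous and rational piecewise linear.

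**Lemma 5.2.** *Write $Z=Z_q$, and let $\sigma$ be a position of $L$.*

1. *We have $P_0Z(\sigma)\approx L$ and $|Z(\sigma)|\le C(|\sigma|+1)$. If $\sigma$ is poor, then $n(Z(\sigma))=w(x)+O(1)$, with $x$ as in Lemma 5.1.*
2. *If a move gives a position $\sigma'$, then $Z(\sigma')\approx Z(\sigma)$ and their twistings differ by $O(1)$. If there is a fatal move, then $Z(\sigma)\approx *$.*
3. *Let $m$ be visible or short. Either $mL$ has a position $\sigma'$ with $Z(\sigma')\approx Z(\sigma)$ and twistings differing by $O(1)$, or $mL$ is loose and $Z(\sigma)\approx *$.*

*Proof.* Part (1) follows from the construction, (F2) and Lemma 5.1. For the rest we use two bounded changes.

First, a marked point can be moved to an adjacent period, preserving the order of the marked points. Extend its chords along the boundaries of their faces. The two graphs then differ inside two periods, in one of finitely many ways.

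Second, a chord can be rerouted around a disc whose boundary has at most $C$ dividing points, at the cost of at most $C$ crossings. By (F2) this is a bounded number of stabilizations. It follows also that changing the dividing set inside such a disc changes minimal crossing numbers by at most $C$.

For (2), reroute the chords around the attaching arc. They now lie on both the old and the new faces, and the first claim follows. For a fatal move they miss the two opposite bypasses, so the rerouted graph is loose.

For (3), suppose first that $m$ is visible. Move the marked points away from the few periods around $m$. Attach $m$ to the tube, and extend the faces to rulings of the new tube through an invariant collar. Each adjacent face changes by a convex patch with boundedly many dividing points on its boundary. The chords stay in place, so we have destabilized the realization of $Z$ once.

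If all the new balls are tight, we have a position $\sigma'$. The two bounded changes then take our realization to $Z(\sigma')$. Otherwise there is an overtwisted disc in a new ball, or next to a copy of a face containing no chord. It misses $Z$.

If $m$ is short, make the same construction, fixing the chords outside the tube. The whole tube has bounded length. So the old and new graphs differ inside the standard ball formed by the tube and $m$, in one of finitely many ways, and the same conclusions hold. ∎

## 6. Shortening across a flat lamination

This is the only section that uses the topological hypotheses on $M$.

Fix a solution $x$ for a flat branched surface, with $|n(x)|=1$. We picture $\lambda_x$ as a foliation of the fibred neighbourhood of its support. We call the interval fibres *ties*. The graph $G$ meets the neighbourhood in ties. Splitting along compact pieces of leaves does not change measures.

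We use two published results.

- A measured lamination is a finite union of families of compact leaves and exceptional minimal laminations [MS, I.3.2].
- Let $\mu$ be an exceptional minimal measured lamination in a closed orientable irreducible manifold other than $T^3$. Suppose it is fully carried by a branched surface that carries no sphere. Then some leaf is not a plane. Moreover, if a simple closed curve is essential in its leaf, so are all sufficiently close parallel curves in nearby leaves. See [L2, Lemma 3.3 and the first paragraph of the proof of Lemma 3.4].

**Lemma 6.1.** *After a finite splitting, each component of the foliated neighbourhood $U$ is one of the following:*

- *$T^2\times I$, foliated by tori;*
- *a circle bundle over a thickened train track, foliated by the preimages of the leaves of a minimal measured foliation.*

*Proof.* Compact leaves are tori or Klein bottles. Splitting along the Klein bottles gives components of the first kind. Now let $\mu$ be an exceptional minimal part, and let $F$ be a two-sided leaf of it.

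The leaf $F$ is planar. Otherwise, since $F$ is dense and has no holonomy, it would contain a compact connected subsurface of genus at least two. Splitting along that subsurface and taking positive integer weights would give a closed carried surface containing it. This contradicts flatness.

Choose an essential two-sided simple closed curve in some leaf. Let $A$ be a thin annulus of ties through it, meeting $\mu$ in essential circles. By minimality, every point of $F$ lies within a bounded distance, in $F$, of one of these circles.

Suppose a component of $F$ cut along $A$ has at least three boundary circles. Then $F$ contains a pair of pants with three essential boundary curves. Its nearby parallel copies in $F$ have the same property, so each has three unbounded complementary components. By minimality, each such component contains another copy at bounded distance. So $F$ has exponential growth.

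But the holonomy pseudogroup is generated by finitely many isometries of intervals. Finitely generated groups of isometries of $\mathbb R$ are virtually abelian, so leaves have polynomial growth. This is a contradiction.

Every component of $F$ cut along $A$ is therefore a compact annulus of bounded size. These annuli fall into finitely many parallel families, whose closure is $\mu$. Splitting between the families, and along any limiting Möbius bands, gives the circle bundle. ∎

A boundary torus $T$ of a component of the second kind consists of $k(T)\ge1$ annuli in leaves, alternating with $k(T)$ annuli of ties. The latter lie over the cusps of the track.

**Lemma 6.2.** *Some torus $T\subset\partial U$ has a compressing disc $D$ outside $U$ such that one of the following holds:*

- *(a) $T$ lies on a $T^2\times I$ component;*
- *(b) $k(T)=1$ and $\partial D$ meets the circle fibre once;*
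- *(c) $\partial D$ is a circle fibre.*

*Proof.* Suppose not. Choose disjoint compressing discs, one for each boundary torus that compresses outside $U$. Attach their neighbourhoods to $U$ and cap the resulting spheres abstractly. Let $\widehat U$ be a component of the result.

Since (a) and (c) fail, $\widehat U$ is either $T^2\times I$ or a Seifert manifold. In the second case, its base is the thickened track with some boundary circles capped by discs having cone orders $p\ge1$. Since (b) fails, $1/p\le k/2$ for each cap.

Choose a two-sided closed curve carried by the track. On either side of it, each cusp contributes $-\frac12$ to the orbifold Euler characteristic, and each cap contributes $1/p$. So each side has nonpositive orbifold Euler characteristic. The vertical torus over the curve is therefore $\pi_1$-injective in $\widehat U$, and so is $\partial\widehat U$.

In both cases $\widehat U$ contains a $\pi_1$-injective torus lying in $U$. All remaining boundary tori are incompressible on both sides, so $\pi_1\widehat U$ injects into $\pi_1M$. This contradicts atoroidality. ∎

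For a scheme on $Z_q$, define its *gain* at $x$ to be $g=1-|\ell_\Phi(w(x))|$. Call the scheme *$\varepsilon$-good* at $x$ if
$$g>0,\qquad \ell_\Phi(w(x))<n(x)+\varepsilon g,\qquad \ell_{P_i}(w(x))<n(x)+\varepsilon\ \text{ for all }i. \tag{1}$$

**Proposition 6.3.** *For every $\varepsilon>0$, some scheme on some $Z_q$ is $\varepsilon$-good at $x$.*

*Proof.* **Step 1: a sphere and a collar.** We construct a sphere $S$, a disc $\Delta\subset S$ lying in a leaf, and a foliated collar $\Delta\times[0,\theta]$ meeting $S$ only in $\Delta$. We also change $G$ by disc moves so that it meets $S$ only in $\Delta$ and meets the collar in ties.

The *reduced measure* of an edge will mean its measure outside the collar. Measures are stated up to errors that can be made arbitrarily small once $\theta$ is chosen. Take $T$ and $D$ from Lemma 6.2, with $D$ transverse to $G$.

*Cases (a) and (b).* Let $A$ be the part of $T$ lying in a leaf. It meets $G$ in $a\ge1$ points; in case (b) we arrange this by splitting further from the cusp. Take a foliated collar $A\times[0,\theta]\subset U$.

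For each point of $G\cap D$, push a finger of $G$ along $D$ to $\partial D\cap A$, and then up a tie to just above the collar. The new graph misses $D$. Each finger adds two ties crossing the collar, and no other measure.

Let $S$ be $T$ compressed along $D$. Since $A\setminus\partial D$ is connected, a disc $\Delta$ in it contains all the intersections of the new graph with $S$.

Each edge has gained at most $2\theta|G\cap D|$ in measure. Its reduced measure is at most its original measure, and the total reduced measure is $1-a\theta$. Choose $\theta$ small.

*Case (c).* In the base of the circle bundle, take a tie segment $J$ of measure $\kappa$, starting on a leaf segment of the boundary circle below $T$. By minimality, the first returns to $J$ divide the base into at most $R$ foliated rectangles, where $R$ is independent of $\kappa$. Each has width at most $\kappa$.

Let $s>0$ be the measure of the part of $G$ in this component of $U$. Then some rectangle, of width $2\theta$, is crossed by $a$ ties of $G$ with
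$$a\theta\ge s/(2R).$$

Let $c$ be the bottom leaf of the middle half of this rectangle. Extend both ends of $c$ to the boundary along disjoint ties next to $J$, obtaining an embedded arc. The annulus over this arc, capped by two copies of $D$, is a sphere $S$. Choose a disc $\Delta$ over the interior of $c$ containing the $a$ intersections with $G$. The middle half of the rectangle provides its collar.

The other intersections of $G$ with $S$ are $b=2|G\cap D|$ points in the caps, and $b$ is independent of $\kappa$. Drag each of them along $S$ into $\Delta$ by a finger move. Lift the strand above $\Delta$ over the top of the collar, so that it crosses the collar in a tie. Each finger adds measure at most $2\kappa+2\theta\le3\kappa$.

Thus no edge gains more than $3b\kappa$, and the total reduced measure is at most $1-s/(2R)+3b\kappa$. Choose $\kappa$ small.

In every case the inequalities (1) now hold, with measures in place of $\ell_{P_i}$ and reduced measures in place of $\ell_\Phi$.

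**Step 2: a cut edge.** In $\Delta$, choose disjoint arcs from the intersection points to a small neighbourhood of one point. The products of these arcs with $[0,\theta]$ give disc moves that gather the ties into one thin bundle, without changing measures.

Push the interior of $\Delta$ halfway up the collar. Now $S$ meets the graph only in the bundle. Collapse the bundle to a single edge $z$, obtaining $Y$. Omitting $z$ from the measure gives the reduced measure.

**Step 3: patterns.** Let $H$ be the union of all the graphs used, with the bundle collapsed. Outside $G$ it consists of finitely many tie segments, together with arcs lying in leaves or outside $U$.

Before splitting, the foliated neighbourhood is a union of prisms, each a normal disc times an interval. A leaf-preserving isotopy of the prisms moves all the tie segments next to edges of $G$.

The remaining arcs lie in the complement of the prisms, together with thin neighbourhoods of finitely many normal discs. The faces cut this region into balls. They meet it in discs bounded by leaf arcs and by segments of $G$ of negligible measure. By general position, we push the remaining arcs into a neighbourhood of those leaf arcs and segments.

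Thus $H$ becomes a pattern on the union of $G$ with finitely many chords of measure zero, without increasing its measures. Slide the vertices of this union to the nearest marked points of $Z_q$. The pattern has fixed combinatorial length, so this changes its lengths by $O(1/q)$. For large $q$ the strict inequalities (1) persist. ∎

## 7. Almost every stabilization can be removed

**Proposition 7.1.** *Given a rational $\varepsilon>0$, one can compute $q$, a finite list of schemes on $Z_q$, and $\eta>0$ with the following property. At each solution $x$ with $|n(x)|=1$, for each branched surface of Lemma 5.1, some listed scheme is $\varepsilon$-good and has gain at least $2\eta$.*

*Proof.* These solutions form finitely many compact rational polytopes. Each scheme is $\varepsilon$-good on an open subset, defined by rational piecewise linear inequalities. By Proposition 6.3, finitely many such subsets cover.

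Schemes are finite piecewise linear objects, so they can be enumerated. Linear programming tests whether a finite family covers, and then gives $\eta$. Take $q$ to be a common multiple of the values used. ∎

**Theorem 7.2.** *Given a rational $\varepsilon>0$, one can compute $N_1$ with the following property. Every realization $L$ is joined to $*$, or to a realization of weight at most $N_1$, by a path with*
$$n\le n(L)+\varepsilon|L|.$$

*Proof.* Apply Proposition 7.1 with $\varepsilon'=\varepsilon/4$. Let $K$ be a non-loose realization of large weight, and choose a position $\sigma$ of it.

If $\sigma$ is rich, let $K'$ be a destabilization of $K$. If $\sigma$ is poor, take $x$ from Lemma 5.1, choose a scheme that is good at $x/|n(x)|$ with gain at least $2\eta$, and put $K'=\Phi Z_q(\sigma)$.

In the second case the gain is linear in $|K|$. So above a computable weight $N_1$ it absorbs the additive constants of Proposition 3.4 and Lemma 5.2(1). In both cases we obtain
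$$|K'|<|K|,\qquad n(K')\le n(K)+2\varepsilon'(|K|-|K'|),$$
and a path from $K$ to $K'$ with $n\le n(K)+2\varepsilon'|K|$.

Start at $L$ and repeat until we reach $*$ or weight at most $N_1$. The lasting increases in any coordinate telescope to at most $2\varepsilon'|L|$. The temporary increase is at most $2\varepsilon'|L|$ more. ∎

This proves Theorem B(1).

## 8. Proof of Theorem B(2)

Let $G$ be the 1-skeleton of the given triangulation. Apply Proposition 7.1 with $\varepsilon=1$, obtaining $Z=Z_q$, a list of maps $\Phi$, and $\eta$. Add $\Phi_0=P_0$ to the list. For a position $\sigma$, write
$$\Phi\sigma=\Phi(Z(\sigma)),\qquad h_\Phi(\sigma)=|\ell_\Phi(n(Z(\sigma)))|.$$
Then $|\Phi\sigma|\le h_\Phi(\sigma)+C$. Also $\Phi_0\sigma\approx L(\sigma)$ and $h_{\Phi_0}(\sigma)\le|\sigma|+C$.

Call $\Phi$ a *shortcut* for $\sigma$ if $h_\Phi(\sigma)\le(1-\eta)|\sigma|$. Every poor position of large weight has one. To compare shortcuts, we apply Theorem 7.2 to the larger graph $Z$.

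**Lemma 8.1.** *Fix a rational $\delta>0$, and let $N$ exceed a computable bound. If $|\sigma|\le N$, then any $\Phi\sigma$ and $\Phi'\sigma$ are joined through weights at most*
$$\max(h_\Phi(\sigma),h_{\Phi'}(\sigma))+\delta N/2.$$

*Proof.* We have $|Z(\sigma)|\le CN$. Theorem 7.2 gives a path in $\mathcal R(Z)$, with $n\le n(Z(\sigma))+\varepsilon CN$, from $Z(\sigma)$ to some $\zeta$ which is $*$ or has weight at most $N_1$.

Apply $\Phi$ and $\Phi'$ to this path. They are Lipschitz, and $\ell_\Phi,\ell_{\Phi'}$ have nonnegative coefficients. So the resulting paths satisfy the required bound if $\varepsilon$ is small and $N$ is large.

By Proposition 3.4, both $\Phi\zeta$ and $\Phi'\zeta$ are joined to $P_0\zeta$ through weights at most $C(N_1+1)$. For large $N$ this is also within the bound. ∎

Let $C_1\ge1$ bound the change in every $h_\Phi$ in Lemma 5.2(2) and (3). Put $\delta=\eta/(4C_1)$. Take $N_0$ so large that:

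- Lemma 8.1 holds for $N\ge N_0$;
- poor positions of weight at least $N_0/2$ have shortcuts;
- $\delta N_0/100$ exceeds all the additive constants used below.

Let $\mathcal Q$ be the set of components of $\mathcal R_{2N_0}$. We will extend the natural map $\pi$ from the vertices of $\mathcal R_{N_0}$ to $\mathcal Q$ over every $\mathcal R_N$, so that the following hold.

**(A)** The map $\pi$ is constant on the components of $\mathcal R_N$.

**(B)** If $\sigma$ is poor, $N_0/2\le|\sigma|\le N$, and $\Phi$ is a shortcut for $\sigma$, then $\pi(L(\sigma))=\pi(\Phi\sigma)$.

Property (A) for all $N$ proves the theorem. For $N=N_0$, (A) is clear, and (B) follows from Lemma 8.1 with $\Phi'=\Phi_0$. Now let $N>N_0$, and assume both properties for $N-1$.

Let $|\sigma|\le N$. By Lemma 8.1, all $\Phi$ satisfying
$$h_\Phi(\sigma)\le(1-\tfrac34\delta)N \tag{2}$$
give vertices $\Phi\sigma$ in one component of $\mathcal R_{N-1}$. If there is such a $\Phi$, write $\Pi(\sigma)=\pi(\Phi\sigma)$. Every shortcut satisfies (2).

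For a position $\sigma$ of a realization $L$ of weight $N$, define
$$v(\sigma)=\begin{cases}\pi(mL)\ \text{ for any visible }m,&\sigma\text{ rich},\\ \Pi(\sigma),&\sigma\text{ poor}.\end{cases}$$
The first line is well defined by Lemma 4.4(1).

**Claim 1.** *For every visible or short bypass $m$ in $\sigma$, we have $v(\sigma)=\pi(mL)$.*

For rich $\sigma$ this is Lemma 4.4(1). Let $\sigma$ be poor, with shortcut $\Phi$. Destabilize along $m$, and continue along visible bypasses, using Lemma 5.2(3). This gives positions $\sigma_1,\sigma_2,\dots$ of weights $N-1,N-2,\dots$. Stop at the first of the following events:

1. the next destabilization falls under the loose alternative of Lemma 5.2(3);
2. some $\sigma_j$ with $j\ge1$ is poor;
3. $j=\lceil\delta N\rceil$.

Until then the positions $\sigma_j$ are rich, so we can continue. By (A), all the destabilized realizations have $\pi$-value $\pi(mL)$.

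Throughout the sequence,
$$h_\Phi(\sigma_j)\le(1-\eta)N+C_1j\le(1-\eta/2)N,$$
and consecutive vertices $\Phi\sigma_j$ are $\approx$-related. Hence $\Pi(\sigma_j)=\Pi(\sigma)$.

In the first event, $\pi(mL)$ and $\Pi(\sigma)$ both equal $\pi(*)$. In the second, (B) gives $\pi(L(\sigma_j))=\Pi(\sigma_j)$. In the third, $\Phi_0$ satisfies (2) for $\sigma_j$, which gives the same equality. This proves Claim 1.

**Claim 2.** *Non-fatal moves preserve $v$. If $\sigma$ admits a fatal move, then $v(\sigma)=\pi(*)$.*

Let a move relate the positions $\sigma$ and $\sigma'$. If either is rich, they share a visible bypass by Lemma 4.4(2), and Claim 1 applies.

If both are poor, take a shortcut $\Phi$ for $\sigma$. By Lemma 5.2(2), it satisfies (2) for $\sigma'$, and $\Phi\sigma\approx\Phi\sigma'$. So $\Pi(\sigma)=\Pi(\sigma')$.

Finally, suppose $\sigma$ admits a fatal move. If $\sigma$ is rich, apply Lemma 4.4(3). If it is poor, Lemma 5.2(2) gives $\Phi\sigma\approx *$ for any shortcut $\Phi$. This proves Claim 2.

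By Theorem 4.1 and Claim 2, $v(\sigma)$ depends only on $L(\sigma)$, and it equals $\pi(*)$ when $L(\sigma)$ is loose. Define $\pi(L)=v(\sigma)$ at weight $N$. Then (B) holds by construction.

Every new edge of $\mathcal R_N$ joins a non-loose $L'$ of weight $N-1$ to a stabilization $L$. By Lemma 4.2(1) and the remark after it, $L'=mL$ for a visible or short bypass in some position of $L$. Claim 1 gives $\pi(L)=\pi(L')$. So (A) holds, and Theorem B is proved. ∎

## 9. Proof of Theorem A

Subdivide the triangulation if necessary to make it simplicial, and compute $N_0$. There are finitely many positions of weight at most $2N_0$. By Theorem 4.1 we can decide which are loose and which give the same realization. A stabilization changes a position by a fixed local rule: it inserts one boundary-parallel arc into each face along the edge. So we can construct the finite graph $\mathcal R_{2N_0}$.

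Output one position from each component of $\mathcal R_{2N_0}$ that meets $\mathcal R_{N_0}$ and does not contain $*$. By Lemma 2.1 and Theorem B, this list contains each tight contact structure exactly once.

Given one or two positions, increase $N_0$ beyond their weights. A position is tight exactly when it is not joined to $*$ in $\mathcal R_{2N_0}$. Two tight positions are isotopic exactly when they are joined to each other there. ∎

**Other forms of input.** Every contact structure has a position on any subdivision whose vertex stars lie in Darboux balls. A surgery diagram, an open book or a position gives an explicit contact form. This can be $C^1$-approximated by a polynomial form with rational coefficients on a real algebraic model of $M$.

Two such forms define isotopic structures exactly when they are joined by a polygonal path of contact forms with vertices of this kind. Any proposed path can be checked by Tarski's algorithm. Searching over subdivisions, positions and paths therefore converts the input into a position.
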